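# Étale realization of prismatic crystals without Frobenius

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak X$ be a smooth proper formal scheme over $\mathcal O_{\mathbb C_p}$ which is defined over a $p$-adic local field and has projective special fiber. We prove that every relative Breuil–Kisin–Fargues module on $\mathfrak X$, and in particular every locally finite free prismatic crystal, is associated with a continuous representation of the fundamental group of the generic fiber. No Frobenius structure is assumed. The cohomology of this representation is the étale specialization of $A_{\inf}$-cohomology with coefficients. The same argument embeds the convergent isocrystals on the special fiber into the $\mathbb C_p$-representations of the fundamental group. The formal scheme may have any dimension and need not be algebraizable.

## Introduction

Morrow and Tsuji [MT] introduced relative Breuil–Kisin–Fargues modules as coefficients for the $A_{\inf}$-cohomology of [BMS]. Tsuji [Ts] proved that the $A_{\inf}$-cohomology of the module attached to a prismatic crystal is the prismatic cohomology of that crystal. Neither the definition nor this theorem involves a Frobenius structure. The link with the fundamental group does, since the étale realization of [MT] is obtained by taking Frobenius invariants. A module without Frobenius is a priori only a generalized representation in the sense of Faltings [Fa]. We show that on a proper formal scheme it comes from a genuine representation.

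Let $K$ be a finite extension of $\mathbb Q_p$ with residue field $k_0$ and uniformizer $\pi$. Put $C=\mathbb C_p$, and write $\mathcal O$, $k$ and $\mathcal O^\flat\subset C^\flat$ for its ring of integers, its residue field and their tilts. In $A_{\inf}=W(\mathcal O^\flat)$ we have the usual elements $q=[\varepsilon]$, $\mu=q-1$, $\xi=\mu/\varphi^{-1}(\mu)$ and $\tilde\xi=\varphi(\xi)$. As in [Ts], we identify $A_{\inf}/\tilde\xi$ with $\mathcal O$ by $\theta\circ\varphi^{-1}$. Put $t=(\pi^\flat)^p$, and write $t$ also for its Teichmüller lift.

Let $\mathfrak X_0$ be a smooth proper formal scheme over $\mathcal O_K$ whose special fiber $Y_0$ is projective and geometrically connected of dimension $d\geq1$. Put $\mathfrak X=\mathfrak X_0\widehat\otimes\,\mathcal O$ and $Y=Y_0\otimes k$. Let $X$ be the adic generic fiber of $\mathfrak X$, and let $\pi_1(X)$ be its profinite étale fundamental group.

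We call an ideal $y\subset A_{\inf}$ *admissible* if one of the following holds.

- $y=(p)$.
- $y$ is generated by a primitive element of degree one, the ring $A_{\inf}/y$ is isomorphic to $\mathcal O$, and $q$ is not a root of unity in it.

In the second case $y$ lies over a point of the Fargues–Fontaine curve other than $\infty$. Put
$$B_y=\varprojlim_n\,(A_{\inf}/y^n)[1/t],\qquad \mathbb B_y=\varprojlim_n\,(\mathbb A_{\inf,X}/y^n)[1/t].$$
Thus $B_{(p)}=W(C^\flat)$. For the other $y$, the ring $B_y$ is the $B_{\rm dR}^+$ of the corresponding untilt.

**Theorem 0.1** (Theorem 7.2). *Let $\mathbb M$ be a relative Breuil–Kisin–Fargues module without Frobenius on $\mathfrak X$, of rank $r$, and let $y$ be admissible. There is a continuous representation $\mathbb V_y(\mathbb M)$ of $\pi_1(X)$ on a free $B_y$-module of rank $r$, functorial in $\mathbb M$ and compatible with tensor products, with canonical isomorphisms*
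$$\mathbb V_y(\mathbb M)\otimes_{B_y}\mathbb B_y\;\cong\;\mathbb M\otimes_{\mathbb A_{\inf,X}}\mathbb B_y,$$
$$R\Gamma_{A_{\inf}}(\mathfrak X,\mathbb M)\otimes^L_{A_{\inf}}B_y/y^n\;\cong\;R\Gamma(X_{\text{proét}},\mathbb V_y(\mathbb M)/y^n)\qquad(n\geq1).$$

By [Ts, Theorem 0.1], this gives an étale comparison theorem for the prismatic cohomology of every locally finite free crystal on $(\mathfrak X/A_{\inf})_\Delta$.

The argument also applies to coefficients which exist only on the special fiber. Let $y\neq(p)$ be admissible, and assume that $p$ divides $t$ and $\mu$ in $A_{\inf}/y\cong\mathcal O$. Such $y$ exist by Lemma 1.2. Regard $C$ as a $W(k)$-algebra through $W(k)\xrightarrow{\varphi}A_{\inf}\to A_{\inf}/y$.

**Theorem 0.2** (Theorem 8.1). *There is an exact tensor functor $\mathbb V_y$ from convergent isocrystals on $Y$ to finite dimensional continuous $C$-representations of $\pi_1(X)$ such that*
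$$\operatorname{Hom}(\mathcal E,\mathcal E')\otimes_{W(k)}C\xrightarrow{\ \cong\ }\operatorname{Hom}_{\pi_1(X)}(\mathbb V_y(\mathcal E),\mathbb V_y(\mathcal E')).$$

Here the isocrystals carry neither a Frobenius structure nor a filtration.

To prove these theorems, we alternately pull back a crystal by Frobenius and modify it to make its special fiber semistable. The main point is that the denominator of the modification divides a fixed power $t^h$. Indeed, the determinant of a destabilizing quotient has nonzero degree, and such a line bundle can be lifted only to bounded order. The obstruction is its degree multiplied by $(\log q)^d$.

A crystal known modulo $t^a$ is therefore known modulo $t^{pa-h}$ after one step. Over a finite ring there are only finitely many semistable crystals with the given numerical invariants. The process consequently converges to a periodic one, whose limit has a Frobenius structure and defines a finite étale covering of $X$.

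**Remark 0.3.** (1) If $\mathbb M$ has a Frobenius structure with étale realization $\mathbb L$, then $\mathbb V_y(\mathbb M)=\mathbb L\otimes_{\mathbb Z_p}B_y$ by [MT, Proposition 6.15]. For constant coefficients the comparison of cohomology is due to Bhatt, Morrow and Scholze [BMS]. A logarithmic theory of relative Breuil–Kisin–Fargues modules is developed in [DDY].

(2) Generalized representations are related to Higgs modules and connections in [Fa] and [MT], and more recently in [ALRS] and [CLWYZ]. Our theorems concern the further step from generalized to genuine representations. Over the point $\infty$ this step is Faltings' question on semistable Higgs bundles; see [DW] and [Wü] for numerically flat reduction, and [XZ] for recent work in rank two. We do not treat the point $\infty$, where $\log q$ vanishes, nor the case of bad reduction.

(3) The recurrence of Frobenius pullbacks over a finite field goes back to Lange and Stuhler [LS]. Alternating Frobenius with a semistable modification is the idea of the Higgs–de Rham flow of Lan, Sheng and Zuo [LSZ], and is applied to lattices in isocrystals by Esnault and Shiho [ES1]. The modification is Langton's [Lt]. The class used in §3 is a variant of the crystalline first Chern class, and the use of the universal covering in §1 follows [Wü] and [He].

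In §1 and §2 we collect facts on untilts and on crystals. The obstruction to lifting line bundles is computed in §3 and applied to Langton's algorithm in §4. We construct the periodic limit in §5, and the representation in §6. The two theorems are deduced in §7 and §8.

We fix a very ample class $H$ on $Y_0$. Degrees and slopes are taken with respect to $H$, and $\mu_{\max}$ denotes the maximal slope of a torsion free sheaf. We choose compatible powers $t^a\in\mathcal O^\flat$ for $a\in\mathbb Q_{>0}$. A module is *almost zero* if it is killed by all of them.

## 1. Untilts and the universal covering

Let $y$ be admissible. Put $V_y=A_{\inf}/y$ and $C_y=V_y[1/t]$. Let $\mathfrak m$ be the maximal ideal of $V_y$, and normalize the valuation $v=v_y$ by $v(t)=1$.

Let $\mathcal O_y^+$ be the sheaf on $X_{\text{proét}}$ whose value on an affinoid perfectoid $U$ is $\mathbb A_{\inf,X}(U)/y$, and put $\mathcal O_y=\mathcal O_y^+[1/t]$. These are the structure sheaves of an untilt of $U^\flat$. In particular, $\mathcal O_y^+$ is $t$-torsion free, $t$-adically complete, and almost acyclic on affinoid perfectoids. We write $\mathcal O^{\flat+}$ for $\mathcal O^+_{(p)}$. We have
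$$V_y/t^a=\mathcal O^\flat/t^a,\qquad \mathcal O_y^+/t^a=\mathcal O^{\flat+}/t^a\qquad\text{for }a\leq v_y(p).\tag{1.1}$$
The ideal $\varphi(y)$ is again admissible. Frobenius induces an isomorphism $\mathcal O_y\cong\mathcal O_{\varphi(y)}$, and $v_{\varphi(y)}(p)=p\,v_y(p)$.

**Lemma 1.2.** *There is an admissible $y\neq(p)$ such that $p$ divides $t$ and $\mu$ in $V_y$.*

*Proof.* Let $\pi'$ be a uniformizer of a finite extension of $K$ whose ramification index over $K$ is not a power of $p$. By tilting, $C^\flat$ is a completed algebraic closure of both $\mathbb F_p((\pi^\flat))$ and $\mathbb F_p((\pi'^\flat))$. Hence it has a continuous automorphism $\sigma$ with $\sigma(\pi^\flat)=\pi'^\flat$. Let $y$ be the kernel of $\theta\circ W(\sigma)$.

The zeros of $\log q$ are the ideals $(\varphi^n(\xi))$, $n\in\mathbb Z$ [FF]. Comparing the valuations of $[\pi^\flat]$ and $p$ shows that $y$ is none of them. So $y$ is admissible, and $\varphi^{-n}(y)$ has the required property for $n\gg0$. ∎

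Let $\widetilde X\in X_{\text{proét}}$ be the limit of the pointed connected finite étale coverings of $X$. It is a $\pi_1(X)$-torsor over $X$. We use it to regard continuous representations as sheaves on $X_{\text{proét}}$.

**Proposition 1.3.** *(1) Let $\mathbb V^+$ be a continuous representation of $\pi_1(X)$ on a finite free $V_y$-module. Then*
$$R\Gamma(X,\mathbb V^+)\to R\Gamma(X,\mathbb V^+\otimes\mathcal O_y^+)$$
*and its analogues modulo $t^a$ are almost isomorphisms.*

*(2) The module $H^1(\widetilde X,\mathcal O_y^+/t)$ is almost zero. For a profinite set $S$, we have*
$$H^0(\widetilde X\times S,\mathcal O_y)=\operatorname{Map}_{\rm cont}(S,C_y),\qquad H^1(\widetilde X\times S,\mathcal O_y)=0.$$

*Proof.* For an $\mathbb F_p$-local system $\mathbb L$ on a smooth proper rigid space over $C$, the map $R\Gamma(\mathbb L)\otimes\mathcal O^\flat\to R\Gamma(\mathbb L\otimes\mathcal O^{\flat+})$ is an almost isomorphism [Sc, Theorem 5.1 and its proof].

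The action on $\mathbb V^+/t$ factors through a finite group. Hence, for small $\delta>0$, we have $\mathbb V^+/t^\delta\cong\mathbb L\otimes_\kappa\mathcal O^\flat/t^\delta$ for a local system $\mathbb L$ over a finite field $\kappa$. This is a direct summand of $\mathbb L\otimes_{\mathbb F_p}\mathcal O^\flat/t^\delta$. So (1) holds modulo $t^\delta$, and it follows in general by dévissage and passage to the limit.

Apply this with constant coefficients to all finite étale coverings of $X$ and take the colimit. We find that $H^i(\widetilde X\times S,\mathcal O_y^+/t^a)$ is almost isomorphic to $\operatorname{Map}_{\rm cont}(S,V_y/t^a)$ for $i=0$, and to $0$ for $i=1$. Taking the limit over $a$ and inverting $t$ gives (2). ∎

By (2) and descent, $\mathbb V\mapsto\mathbb V\otimes\mathcal O_y$ is an exact tensor equivalence from finite dimensional continuous $C_y$-representations to $\mathcal O_y$-modules which are finite free on $\widetilde X$.

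**Lemma 1.4.** *Let $\mathcal E$ be a locally finite free $\mathcal O_y^+$-module on $\widetilde X$ such that $\mathcal E/t$ is free over $\mathcal O_y^+/t$. Then $\mathcal E[1/t]$ is free over $\mathcal O_y$.*

*Proof.* Let $x_1\in H^0(\widetilde X,\mathcal E/t)$. By Proposition 1.3 (2), we can inductively choose $x_{n+1}\in H^0(\widetilde X,\mathcal E/t^{n+1})$ lifting $t^{1/2^{n+1}}x_n$. The elements $t^{1/2^n}x_n$ are compatible, so they define a section of $\mathcal E$ lifting $t^{1/2}x_1$.

Do this for each member of a basis of $\mathcal E/t$. The resulting sections are locally $t^{1/2}$ times a basis of $\mathcal E$. ∎

## 2. Crystals with coefficients and models

Let $\mathfrak S=W(k_0)[[u]]$ be the Breuil–Kisin prism attached to $\pi$. We map it to $A_{\inf}$ by Frobenius on $W(k_0)$ and by $u\mapsto t$. This is a morphism of prisms which induces the inclusion $\mathcal O_K\to\mathcal O$.

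Choose a finite covering of $\mathfrak X_0$ by affine opens with invertible coordinates $T_1,\dots,T_d$. Let $D$ be the product of their smooth liftings over $\mathfrak S$, with the $\delta$-structure given by $\delta(T_i)=0$. Let $D^\bullet$ be its Čech nerve in $(\mathfrak X_0/\mathfrak S)_\Delta$. By [BS, Proposition 3.13], the nerve exists and commutes with change of the base prism, and the two maps $D\to D^1$ are $(p,u)$-completely flat.

**Definition 2.1.** Let $\Lambda$ be an $\mathfrak S$-algebra in which $p$ and $u$ are nilpotent. A *$\Lambda$-crystal* $\mathcal F$ is a $D\otimes_{\mathfrak S}\Lambda$-module $\mathcal F(D)$ with a stratification over $D^\bullet\otimes_{\mathfrak S}\Lambda$. It is *coherent* if $\mathcal F(D)$ is finitely presented, and *flat* if $\mathcal F(D)$ is flat over $\Lambda$.

The $\Lambda$-crystals form an abelian category on which $\mathcal F\mapsto\mathcal F(D)$ is exact and faithful. A $\varphi$-semilinear homomorphism $\Lambda\to\Lambda'$ defines a pullback functor $\varphi^*$. It preserves flatness, because the relative Frobenius of $D$ is flat.

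We call an affinoid perfectoid $U\in X_{\text{proét}}$ *small* if there is a morphism of prisms $D\to\mathbb A_{\inf,X}(U)$ over $\mathfrak X_0$. The tower $U_\infty$ obtained from one of our charts by adjoining the $p$-power roots of the $T_i$ is small, by $T_i\mapsto[T_i^\flat]^p$. Hence small objects form a basis.

A $V_y/t^a$-crystal $\mathcal F$ has a value $\mathcal F(U)$ on every small $U$. It is an $\mathcal O_y^+(U)/t^a$-module, and the stratification makes it independent of the morphism from $D$.

Let $k_0\subset\kappa\subset k$ be a field, and put $Y_\kappa=Y_0\otimes\kappa$. The map $\mathfrak S\to A_{\inf}\to W(k)$ factors through $W(\kappa)$. A $W_n(\kappa)$-crystal is a prismatic crystal modulo $p^n$ on the Frobenius twist $Y_\kappa^{(1)}$. We use the following known description ([Og], [Li]).

**Proposition 2.2.** *The $W_n(\kappa)$-crystals are equivalent to the quasi-coherent crystals on $(Y_\kappa/W_n(\kappa))_{\rm crys}$. Corresponding objects have the same value on every $p$-torsion free $p$-adic PD-thickening with a $\delta$-structure, which is regarded as a prism over $Y_\kappa^{(1)}$ by Frobenius.*

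Thus we view a coherent $\kappa$-crystal $E$ as a coherent sheaf on $Y_\kappa$ with a quasi-nilpotent integrable connection. Locally this sheaf is the pullback of $E(D)$ by the relative Frobenius. The functor $\varphi^*$ becomes the pullback by the absolute Frobenius.

For $\kappa=k$ and $U$ small, $E(U)$ is the pullback of the sheaf $E$ to the perfect ring $\mathcal O^{\flat+}(U)/\mathfrak m$. To see this, apply the proposition to the Witt vectors of that ring.

We call $E$ *neutral* if it is torsion free and all its Chern classes in positive degrees are numerically trivial. We call it *semistable* if it is slope semistable with respect to subcrystals. Neutrality is preserved by $\varphi^*$. Both properties are invariant under extension of $\kappa$, the second by the uniqueness of the maximal destabilizing subcrystal.

**Definition 2.3.** A *model at $y$* is a compatible system $\mathcal M=(\mathcal M_a)_{a\geq1}$ of flat coherent $V_y/t^a$-crystals with the following property: if $N=\varprojlim_a\mathcal M_a(D)$, then $N[1/t]$ is projective over $(D\widehat\otimes V_y)[1/t]$.

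Its *special fiber* is the $k$-crystal $\overline{\mathcal M}=\mathcal M_1\otimes k$. For $U$ small, put $\mathcal M(U)=\varprojlim_a\mathcal M_a(U)$. The *generic fiber* $\mathcal M_\eta$ is defined by $\mathcal M_\eta(U)=\mathcal M(U)[1/t]$.

A finitely generated $t$-torsion free $D\widehat\otimes V_y$-module is finitely presented [Bo, §7.3, Theorem 4]. Hence multiplication by some power of $t$ on $N$ factors through a finite free module, and it follows that $\mathcal M_\eta(U)=N\otimes\mathcal O_y(U)$. So $\mathcal M_\eta$ is a vector bundle over $\mathcal O_y$, of the same rank as $\overline{\mathcal M}$. The module $\mathcal M(U)$ is finitely generated over $\mathcal O_y^+(U)$, and $\mathcal M(U)/t^a=\mathcal M_a(U)$.

The pullback $\varphi^*\mathcal M$ is a model at $\varphi(y)$. Its generic fiber is the transport of $\mathcal M_\eta$ along $\mathcal O_y\cong\mathcal O_{\varphi(y)}$.

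**Lemma 2.4.** *Let $\mathcal M$ be a model, let $a>h\geq0$ be integers, and let $\mathcal H\subset\mathcal M_a$ be a coherent subcrystal containing $t^h\mathcal M_a$. There is a model $\mathcal M'$ with $\mathcal M'_\eta=\mathcal M_\eta$ and $\mathcal M'_{a-h}=\mathcal H/t^{a-h}\mathcal H$.*

*Proof.* For $b\geq a$, let $\mathcal H_b\subset\mathcal M_b$ be the inverse image of $\mathcal H$, and put $\mathcal M'_{b-h}=\mathcal H_b/t^{b-h}\mathcal H_b$.

The inverse image $N'\subset N$ of $\mathcal H(D)$ is finitely generated and torsion free, and it contains $t^hN$. Since $t^bN\subset t^{b-h}N'$, we have $\mathcal M'_{b-h}(D)=N'/t^{b-h}N'$. So $\mathcal M'$ is a model. The inclusion $N'\to N$ and the map $t^h\colon N\to N'$ define morphisms of models, and these identify the generic fibers. ∎

Finally we descend to finite rings. A *coefficient ring* for $y$ is a subring $R\subset V_y$ of the following kind.

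- If $y=(p)$, it is the ring of integers of a finite extension of $k_0((t))$.
- Otherwise, it is the ring of integers of a finite extension of $\mathbb Q_p$ in $C_y$ which contains an element of valuation $1$.

For an integer $a\geq1$, put $R_a=R/(R\cap t^aV_y)$. We use $R_a$ only when $\mathfrak S\to V_y/t^a$ factors through it, which holds for all large $R$.

The ring $V_y/t^a$ is the filtered union of the finite rings $R_a$, and it is faithfully flat over each of them. Therefore *every flat coherent $V_y/t^a$-crystal descends to a flat coherent $R_a$-crystal for some $R$*.

## 3. Degrees of line bundles which lift to an untilt

Let $\operatorname{sp}\colon X\to Y$ be the specialization map. Since $\mathfrak X\otimes\mathcal O/\pi=Y\otimes_k\mathcal O/\pi$, the sheaf $\mathcal O^{\flat+}/\pi^\flat$ is an algebra over $\operatorname{sp}^{-1}\mathcal O_Y$. So is its quotient $\overline{\mathcal O}=\mathcal O^{\flat+}/\mathfrak m\mathcal O^{\flat+}$, which equals $\mathcal O_y^+/\mathfrak m\mathcal O_y^+$ for every $y$.

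Assume first that $y\neq(p)$. Take the boundary map of
$$1\to1+\mathfrak m\mathcal O_y^+\to(\mathcal O_y^+)^\times\to\overline{\mathcal O}^\times\to1\tag{3.1}$$
and compose it with the logarithm. This defines a homomorphism
$$c_y\colon\operatorname{Pic}(Y)\to H^1(X,\overline{\mathcal O}^\times)\to H^2(X,\mathcal O_y).$$

We need a refinement with supports. Put $\delta=\min(1/p,v(p))$, and choose $e$ such that $\log(1+t^\delta\mathcal O_y^+)\subset p^{-e}\mathcal O_y^+$. For an effective divisor $Z\subset Y$, the pullback of $\mathcal O_Y(Z)$ to $\mathcal O_y^+/t^\delta$ is trivialized outside $\operatorname{sp}^{-1}(Z)$. The analogue of (3.1) modulo $t^\delta$ therefore gives a class
$$c_y(Z)\in H^2_{\operatorname{sp}^{-1}(Z)}(X,p^{-e}\mathcal O_y^+)$$
whose image is $c_y(\mathcal O_Y(Z))$. The integer $e$ does not depend on $Z$.

Trivialize $\mathbb Z_p(1)$ by $\varepsilon$. By [LRZ], there is a trace map $H^{2d}(X,\mathbb Z_p)\to\mathbb Z_p$ which sends the cycle class of every $C$-point to $1$. By Proposition 1.3 (1) and the finiteness of $H^*(X,\mathbb Z_p)$, it extends to
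$$\operatorname{tr}_y\colon H^{2d}(X,\mathcal O_y)\to C_y,$$
and $\operatorname{tr}_y$ sends the image of $H^{2d}(X,\mathcal O_y^+)$ into $V_y$.

**Proposition 3.2.** *For $L_1,\dots,L_d\in\operatorname{Pic}(Y)$ we have, up to a sign depending only on conventions,*
$$\operatorname{tr}_y\bigl(c_y(L_1)\cdots c_y(L_d)\bigr)=(L_1\cdots L_d)\,(\log q)^d.$$

*Proof.* Both sides are multilinear. We may therefore assume that $L_i=\mathcal O_Y(Z_i)$ for divisors $Z_i$ meeting transversally in a finite set. The product of the $c_y(Z_i)$ is then a sum, over the points $x$ of this set, of classes supported on $\operatorname{sp}^{-1}(x)$.

By excision, we may compute the term at $x$ on the generic fiber $U$ of a small affine neighborhood $\mathfrak U$ of $x$ in $\mathfrak X$. Lift equations of the $Z_i$ to functions $f_i$ on $\mathfrak U$. By Hensel's lemma, the divisors $f_i=0$ meet transversally in a single $C$-point $\tilde x$ of $\operatorname{sp}^{-1}(x)$.

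The Teichmüller map $(\mathcal O^{\flat+})^\times\to(\mathcal O_y^+)^\times$ defines a morphism from the Kummer sequence
$$0\to\mathbb Z_p(1)\to(\mathcal O^{\flat+})^\times\xrightarrow{\ \sharp\ }(\widehat{\mathcal O}_X^+)^\times\to1$$
to (3.1). On the right it is the reduction map, and on the left it sends $\varepsilon$ to $q$. Hence $c_y(Z_i)|_U$ is $\log q$ times the image of the étale class of the divisor $f_i=0$.

The product of these étale classes is the class of $\tilde x$. Thus each point $x$ contributes $(\log q)^d$ to the trace. ∎

We call an open subset $Y^\circ\subset Y$ *big* if its complement has codimension at least two. We put $X^\circ=\operatorname{sp}^{-1}(Y^\circ)$.

**Proposition 3.3.** *Let $y$ be admissible, possibly $y=(p)$, and let $b\geq1$. There is an integer $a(y,b)\geq1$ with the following property.*

*Let $L\in\operatorname{Pic}(Y)$ satisfy $|\deg L|\leq b$. Suppose that, for some big open $Y^\circ$, the module $L\otimes\overline{\mathcal O}$ on $X^\circ$ lifts to an invertible $\mathcal O_y^+/t^{a(y,b)}$-module. Then $\deg L=0$.*

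*Proof.* If $y\neq(p)$, put $z=y$. Otherwise choose any admissible $z\neq(p)$. Let $\delta$ and $e$ be the constants attached to $z$ above.

We claim that for every $j\geq2$ there is an $a$, independent of $L$ and $Y^\circ$, such that a lifting modulo $t^a$ forces $c_z(L)|_{X^\circ}$ to come from $H^2(X^\circ,p^j\mathcal O_z^+)$. Such a lifting shows that the boundary of $L\otimes\overline{\mathcal O}$ comes from $H^2(X^\circ,1+t^a\mathcal O_y^+)$.

If $z=y$, it suffices to take $t^a\in p^jV_y$. If $y=(p)$, take $a\geq p^{j+e}\delta$. Then $1+t^a\mathcal O^{\flat+}$ is contained in $(1+t^\delta\mathcal O^{\flat+})^{p^{j+e}}$. The Teichmüller map sends this into $(1+t^\delta\mathcal O_z^+)^{p^{j+e}}$, whose logarithm lies in $p^j\mathcal O_z^+$. This proves the claim.

Choose $Z_1,\dots,Z_{d-1}\in|H|$ whose intersection $Z$ lies in $Y^\circ$. The product of the $c_z(Z_i)$ is supported on $\operatorname{sp}^{-1}(Z)$, a closed subset of $X$ contained in $X^\circ$. By excision, its product with $c_z(L)$ depends only on $c_z(L)|_{X^\circ}$. That product therefore comes from $H^{2d}(X,p^{j-(d-1)e}\mathcal O_z^+)$. Proposition 3.2 gives
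$$\deg L\cdot(\log q)^d\in p^{j-(d-1)e}V_z.$$
Since $z$ is admissible, $\log q\neq0$ in $C_z$. For $j$ large in terms of $z$ and $b$, no nonzero integer of absolute value at most $b$ satisfies this relation. ∎

## 4. Semistable reduction with bounded denominators

Fix a rank $r\geq1$.

**Lemma 4.1.** *(1) There is an integer $b_r\geq1$ such that $\mu_{\max}(\varphi^*E)\leq b_r$ for every $\kappa$ and every semistable neutral $\kappa$-crystal $E$ of rank $r$.*

*(2) Let $R$ be a coefficient ring and let $a\geq1$. The groups $\operatorname{Hom}$ and $\operatorname{Ext}^1$ between coherent $R_a$-crystals are finite. Up to isomorphism, there are only finitely many flat coherent $R_a$-crystals whose special fiber is semistable and neutral of rank $r$.*

*Proof.* (1) Choose $m\geq0$ such that $T_Y(m)$ is globally generated. Let $E'$ be a nonzero proper step of the Harder–Narasimhan filtration of the sheaf $E$. It has positive degree, so it is not stable under the connection. Hence the linear map $E'\to(E/E')\otimes\Omega_Y^1$ is nonzero.

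It follows that consecutive slopes of $E$ differ by at most $mH^d$. So $\mu_{\max}(E)\leq(r-1)mH^d$. By the Riemann–Roch theorem, $E$ has the Hilbert polynomial of $\mathcal O_Y^{\oplus r}$.

Torsion free sheaves on $Y$ with fixed Hilbert polynomial and bounded $\mu_{\max}$ form a bounded family [La, Theorem 4.2]. Hence there is an $n$ such that $E(n)$ is globally generated for all these $E$. Then $(\varphi^*E)(pn)$ is globally generated. Since $\varphi^*E$ has degree zero, this bounds its maximal slope.

(2) Let $\kappa$ be the finite residue field of $R$, and let $E,E'$ be coherent $\kappa$-crystals. The groups $\operatorname{Hom}$ and $\operatorname{Ext}^1$ between the underlying sheaves are finite, and a coherent sheaf on $Y_\kappa$ has only finitely many connections. So these groups are also finite in the category of $\kappa$-crystals.

For an extension of $E$ by $E'$ as $R_a$-crystals, multiplication by a uniformizer defines an element of $\operatorname{Hom}(E,E')$. It vanishes exactly when the extension is a $\kappa$-crystal. Thus $\operatorname{Ext}^1(E,E')$ is finite over $R_a$ too. The first assertion follows by dévissage.

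By boundedness, the sheaves in (1) are given by $\kappa$-points of a Quot scheme of finite type. So there are finitely many possible special fibers $E$. A flat $R_a$-crystal is an iterated extension of a fixed number of copies of its special fiber, and the second assertion follows. ∎

Let $R$ be a coefficient ring for $y$ with uniformizer $\varpi$. Let $\mathcal F$ be a flat coherent $R_a$-crystal whose special fiber is neutral of rank $r$. Langton's algorithm is the following construction.

Put $\mathcal F^0=\mathcal F$ and $E^i=\mathcal F^i/\varpi\mathcal F^i$. If $E^i$ is not semistable, let $G^i$ be its maximal destabilizing subcrystal, and put
$$Q^i=E^i/G^i,\qquad\mathcal F^{i+1}=\operatorname{Ker}(\mathcal F^i\to Q^i).$$

**Proposition 4.2.** *Let $b\geq1$ be an integer and put $h=r^2b\cdot a(y,rb)$. Assume that $a>h$ and $\mu_{\max}(E^0)\leq b$. Then the algorithm stops at an index $i$ with $v(\varpi^i)<h$. The $R_{a-h}$-crystal*
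$$\operatorname{St}(\mathcal F)=\mathcal F^i\otimes_RR_{a-h}$$
*is flat, and its special fiber is semistable and neutral of rank $r$.*

Note that $h$ does not depend on $R$, $a$ or $\mathcal F$.

*Proof.* Write $R_a=R/\varpi^n$. As an $R$-module, $\mathcal F(D)$ is $P/\varpi^nP$ for a free module $P$. Moreover $\mathcal F^i(D)=P^i/\varpi^nP$ with $\varpi^iP\subset P^i\subset P$. Hence $\mathcal F^i/\varpi^{n-i}\mathcal F^i$ is flat over $R/\varpi^{n-i}$. For $i+2\leq n$ we also obtain an exact sequence
$$0\to Q^i\xrightarrow{\ \varpi\ }E^{i+1}\to G^i\to0.\tag{4.3}$$
So the $E^i$ are torsion free and have the same class in $K_0(Y_\kappa)$. In particular, they are neutral.

Put $n'=h/v(\varpi)$, an integer smaller than $n$. It remains to show that $E^0,\dots,E^{n'-1}$ cannot all be unstable. Suppose that they are.

Every nonzero subcrystal of $Q^i$ has smaller slope than $G^i$. By (4.3), the slope of $G^{i+1}$ is therefore at most that of $G^i$. If the slopes are equal, then $G^{i+1}\to G^i$ is injective. So the pair (slope, rank) of $G^i$ is non-increasing in the lexicographic order.

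This pair takes at most $r^2b$ values, because $0<\deg G^i\leq rb$. Hence it is constant on an interval $j\leq i<j+m$ with
$$m\,v(\varpi)\geq a(y,rb).$$
For consecutive indices in this interval, $G^{i+1}\to G^i$ is an isomorphism on a big open subset. By (4.3), so is $\varpi\colon Q^i\to Q^{i+1}$. Choose a big open subset on which all these maps are isomorphisms and $Q^j$ is locally free.

The crystal $\mathcal Q=\mathcal F^j/\mathcal F^{j+m}$ is killed by $\varpi^m$ and has a filtration with graded pieces $Q^j,\dots,Q^{j+m-1}$. On the chosen open subset, $\varpi$ identifies each piece with the next. There $\mathcal Q$ is flat over $R/\varpi^m$ with special fiber $Q^j$, and hence locally free.

Extend scalars to $V_y/\varpi^m$, evaluate on the small objects over this open subset, and take the top exterior power. We obtain a lifting of $\det(Q^j)\otimes\overline{\mathcal O}$ to an invertible $\mathcal O_y^+/\varpi^m$-module. Since $-rb\leq\deg Q^j<0$, this contradicts Proposition 3.3. ∎

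The algorithm involves no choices. If $a\geq a'>h$, its subcrystals are the inverse images of those obtained from $\mathcal F\otimes R_{a'}$. Therefore
$$\operatorname{St}(\mathcal F)\otimes R_{a'-h}\cong\operatorname{St}(\mathcal F\otimes R_{a'}).\tag{4.4}$$

## 5. Frobenius pullbacks of semistable crystals

In this section $y=(p)$, and $R\subset\mathcal O^\flat$ is a coefficient ring. From now on, $h$ denotes the constant of Proposition 4.2 for $y=(p)$ and $b=b_r$. Put
$$a_0=h+1,\qquad a_{j+1}=pa_j-h.$$
The sequence $(a_j)$ is strictly increasing, and $a_j\leq p^ja_0$. It does not depend on $R$.

Let $S_a$ be the set of isomorphism classes of flat coherent $R_a$-crystals with semistable neutral special fiber of rank $r$. It is finite by Lemma 4.1 (2).

The Frobenius of $R$ induces $R_a\to R_{pa}$, so $\varphi^*$ takes $R_a$-crystals to $R_{pa}$-crystals. By Lemma 4.1 (1) and Proposition 4.2, we obtain maps
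$$\Phi=\operatorname{St}\circ\varphi^*\colon S_a\to S_{pa-h}\qquad(a\geq a_0).$$
They commute with reduction by (4.4).

**Proposition 5.1.** *Let $\mathcal F\in S_{a_0}$, and suppose that $\Phi^m\mathcal F\equiv\mathcal F \bmod t^{a_0}$ for some $m\geq1$. There is a model $\mathcal G$ at $(p)$ with the following properties.*

*(1) For all $j\geq0$, we have $\mathcal G_{a_{jm}}\cong\Phi^{jm}\mathcal F\otimes_R\mathcal O^\flat$.*

*(2) The bundle $\mathcal G_\eta$ is free of rank $r$ on a finite étale covering of $X$.*

*Proof.* Applying $\Phi^{jm}$ to the hypothesis gives
$$\Phi^{(j+1)m}\mathcal F\equiv\Phi^{jm}\mathcal F\bmod t^{a_{jm}}.$$
Choose such isomorphisms. They define a compatible system $\mathcal P=(\mathcal P_a)_a$ of flat coherent $R_a$-crystals with $\mathcal P_{a_{jm}}\cong\Phi^{jm}\mathcal F$.

The construction in Lemma 2.4 applies equally over $R$, and defines a compatible system $\Phi^m\mathcal P$. By construction, $(\Phi^m\mathcal P)_a\cong\mathcal P_a$ for every $a$. The sets of these isomorphisms are finite by Lemma 4.1 (2), so their inverse limit is nonempty. Hence $\Phi^m\mathcal P\cong\mathcal P$.

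Put $N=\varprojlim_a\mathcal P_a(D)$. The operation $\operatorname{St}$ has no effect after inverting $t$. Hence $N[1/t]$ is isomorphic to its pullback by the $m$-th power of the absolute Frobenius of the noetherian ring $(D\widehat\otimes R)[1/t]$.

Every Fitting ideal $I$ of $N[1/t]$ therefore satisfies $I=I^{[p^m]}\subset I^2$, and so is generated by an idempotent. Thus $N[1/t]$ is projective. Consequently $\mathcal G=\mathcal P\otimes_R\mathcal O^\flat$ is a model. It satisfies (1), and $(\varphi^m)^*\mathcal G_\eta\cong\mathcal G_\eta$.

A finite projective module over an $\mathbb F_p$-algebra, with an isomorphism to its pullback by the $m$-th Frobenius, has a basis of fixed vectors after a finite étale extension [Ka, Proposition 4.1.1]. Apply this to $\mathcal G_\eta(U)$ for small $U$, and use the tilting equivalence. We find that $\mathbb L=\mathcal G_\eta^{\varphi^m=1}$ is an $\mathbb F_{p^m}$-local system of rank $r$ on $X$, and that
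$$\mathcal G_\eta=\mathbb L\otimes_{\mathbb F_{p^m}}\mathcal O_{(p)}.$$
A finite étale covering trivializing $\mathbb L$ gives (2). ∎

## 6. The representation attached to a model

**Theorem 6.1.** *Let $y$ be admissible, and let $\mathcal M$ be a model at $y$ with neutral special fiber. Then $\mathcal M_\eta$ is free on $\widetilde X$. Equivalently, $\mathcal M_\eta\cong\mathbb V\otimes\mathcal O_y$ for a continuous $C_y$-representation $\mathbb V$ of $\pi_1(X)$.*

*Proof.* Let $r$ be the rank of $\mathcal M$, and keep the constants $h$ and $a_j$ of §5. The conclusion is unchanged if we replace $(y,\mathcal M)$ by $(\varphi(y),\varphi^*\mathcal M)$, or $\mathcal M$ by a model with the same generic fiber.

(Step 1) After finitely many Frobenius pullbacks, we may assume that $v_y(p)\geq a_0$. Choose an integer $b\geq\max(1,\mu_{\max}(\overline{\mathcal M}))$. Descend $\mathcal M_a$ to a coefficient ring for $y$, where $a$ exceeds the constant of Proposition 4.2 for this $y$ and $b$. That proposition and Lemma 2.4 allow us to assume that $\overline{\mathcal M}$ is semistable.

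By (1.1), $\mathcal M_{a_0}$ is an $\mathcal O^\flat/t^{a_0}$-crystal. It descends to some $\mathcal F\in S_{a_0}$ over a coefficient ring $R\subset\mathcal O^\flat$. We keep this $R$ fixed.

(Step 2) We construct models $\mathcal M^{(j)}$ at $\varphi^j(y)$ such that
$$\mathcal M^{(j)}_\eta=(\varphi^j)^*\mathcal M_\eta,\qquad\mathcal M^{(j)}_{a_j}\cong\Phi^j\mathcal F\otimes_R\mathcal O^\flat.$$
Put $\mathcal M^{(0)}=\mathcal M$. Suppose that $\mathcal M^{(j)}$ is given. We have
$$pa_j\leq p^{j+1}a_0\leq v_{\varphi^{j+1}(y)}(p).$$
So (1.1) applies, and the reduction of $\varphi^*\mathcal M^{(j)}$ modulo $t^{pa_j}$ is the scalar extension of $\varphi^*\Phi^j\mathcal F$. Apply Lemma 2.4 to the subcrystal which Langton's algorithm produces over $R$. The result is $\mathcal M^{(j+1)}$.

Since $S_{a_0}$ is finite, there are $i\geq0$ and $m\geq1$ with $\Phi^{i+m}\mathcal F\equiv\Phi^i\mathcal F\bmod t^{a_0}$. Replace $\mathcal M$ by $\mathcal M^{(i)}$ and $\mathcal F$ by $\Phi^i\mathcal F\bmod t^{a_0}$, and repeat the construction. We may then assume that $i=0$.

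Proposition 5.1 gives a model $\mathcal G$ at $(p)$, and a finite étale covering $X'\to X$ on which $\mathcal G_\eta$ is free, such that
$$\mathcal M^{(jm)}_{a_{jm}}\cong\mathcal G_{a_{jm}}\qquad\text{for all }j\geq0.\tag{6.2}$$

(Step 3) Cover $X'$ by finitely many small objects $U_\alpha$. Cover each $U_\alpha\times_{X'}U_\beta$ by finitely many small objects $U_{\alpha\beta\gamma}$. Let $e_1,\dots,e_r$ be a basis of $\mathcal G_\eta$ on $X'$.

After multiplying the basis by a power of $t$, we may lift $e_i$ to elements $e_{i\alpha}\in\mathcal G(U_\alpha)$. After a further such multiplication, we may assume that $e_{i\alpha}=e_{i\beta}$ in every $\mathcal G(U_{\alpha\beta\gamma})$. Since the $\mathcal G(U_\alpha)$ are finitely generated, there is an integer $s$ such that $t^s\mathcal G(U_\alpha)$ lies in the span of the $e_{i\alpha}$ for every $\alpha$.

The integer $s$ does not depend on $j$. Choose $j$ with $a:=a_{jm}>s$, and put $\mathcal N=\mathcal M^{(jm)}$ and $y'=\varphi^{jm}(y)$. By (6.2), we can lift the classes of the $e_{i\alpha}$ modulo $t^a$ to elements $f_{i\alpha}\in\mathcal N(U_\alpha)$. Let $P_\alpha$ be their span over $\mathcal O_{y'}^+(U_\alpha)$. Then
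$$t^s\mathcal N(U_\alpha)\subset P_\alpha+t^a\mathcal N(U_\alpha).$$
By Nakayama's lemma, $t^s\mathcal N(U_\alpha)\subset P_\alpha$. The $r$ elements $f_{i\alpha}$ therefore generate the projective module $\mathcal N_\eta(U_\alpha)$ of rank $r$, and so form a basis of it.

On $U_{\alpha\beta\gamma}$, the difference $f_{i\beta}-f_{i\alpha}$ lies in $t^a\mathcal N(U_{\alpha\beta\gamma})$. Hence it lies in $t^{a-s}$ times the span of $f_{1\alpha},\dots,f_{r\alpha}$. So the transition matrices between our bases belong to $1+tM_r(\mathcal O_{y'}^+)$.

The bases thus define a locally free $\mathcal O_{y'}^+$-lattice $\mathcal E\subset\mathcal N_\eta|_{X'}$ such that $\mathcal E/t$ is free. By Lemma 1.4, $\mathcal N_\eta$ is free on $\widetilde X$. Hence so is $\mathcal M_\eta$. ∎

## 7. Comparison with $A_{\inf}$-cohomology

We recall the following results of [MT].

- Evaluation on the prisms $\mathbb A_{\inf,X}(U)$ defines a fully faithful functor $\mathbb M_{\rm BKF}$ from locally finite free crystals on $(\mathfrak X/A_{\inf})_\Delta$ to relative Breuil–Kisin–Fargues modules.
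- Consider an affine open with invertible coordinates. Let $A^\square$ be its framed lifting along $\theta$, and put $\Gamma=\mathbb Z_p^d$. Then relative Breuil–Kisin–Fargues modules on this open are equivalent to finite projective $A^\square$-modules with a continuous semilinear $\Gamma$-action which is the identity modulo $\mu$.
- On the same open, locally finite free crystals are equivalent to finite projective modules over the Frobenius twist $A^{\square(1)}$ with a quasi-nilpotent $q$-Higgs field $(\gamma_i-1)/\mu$. In these terms $\mathbb M_{\rm BKF}$ is scalar extension along the relative Frobenius $A^{\square(1)}\to A^\square$.

**Lemma 7.1.** *For every relative Breuil–Kisin–Fargues module $\mathbb M$, there is a locally finite free crystal $\mathcal F$ with $\varphi^*\mathbb M\cong\mathbb M_{\rm BKF}(\mathcal F)$.*

*Proof.* By full faithfulness, the assertion is Zariski local. Let $N$ be the $A^\square$-module corresponding to $\mathbb M$. Then $\varphi^*\mathbb M$ corresponds to the scalar extension of the $A^{\square(1)}$-module $N\otimes_{A_{\inf},\varphi}A_{\inf}$.

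On this module $\Gamma$ acts trivially modulo $\varphi(\mu)=\mu\tilde\xi$. So its $q$-Higgs field is divisible by $\tilde\xi$, and hence quasi-nilpotent. ∎

**Theorem 7.2.** *Theorem 0.1 holds with $\mathbb V_y(\mathbb M)=H^0(\widetilde X,\mathbb M\otimes\mathbb B_y)$.*

*Proof.* We first show that $\mathbb M\otimes\mathcal O_y$ is free on $\widetilde X$. By Lemma 7.1, after replacing $y$ by $\varphi(y)$, we may assume that $\mathbb M=\mathbb M_{\rm BKF}(\mathcal F)$. The reductions $\mathcal F\otimes V_y/t^a$ form a model with generic fiber $\mathbb M\otimes\mathcal O_y$.

By Proposition 2.2, the base change of $\mathcal F$ to $W(k)$ is a locally free crystal on $(Y/W(k))_{\rm crys}$. Its value on $Y$ is the special fiber of the model. The crystalline Chern classes of the value of a locally free crystal vanish [ES2, Theorem 1.1]. So the special fiber is neutral, and Theorem 6.1 applies.

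The graded pieces of the $y$-adic filtration of $\mathbb M\otimes\mathbb B_y$ are isomorphic to $\mathbb M\otimes\mathcal O_y$. By Proposition 1.3 (2), they have no $H^1$ on $\widetilde X$. Hence a basis of $\mathbb M\otimes\mathcal O_y$ on $\widetilde X$ lifts to a basis of $\mathbb M\otimes\mathbb B_y$.

The same dévissage gives
$$H^0(\widetilde X\times S,\mathbb B_y)=\operatorname{Map}_{\rm cont}(S,B_y),$$
where $B_y$ has the inverse limit of the natural topologies on the $B_y/y^n$. Taking for $S$ a point and then $\pi_1(X)$, we see that $\mathbb V_y(\mathbb M)$ is free of rank $r$ with a continuous action. Descent along $\widetilde X\to X$ gives the first isomorphism of Theorem 0.1. Functoriality and compatibility with tensor products follow from the construction.

We turn to cohomology. The functor $L\eta_\mu$ has no effect after inverting $\mu$, and $\mu$ is a unit of $B_y$. Therefore
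$$R\Gamma_{A_{\inf}}(\mathfrak X,\mathbb M)\otimes^L_{A_{\inf}}B_y/y^n\cong R\Gamma(X,\mathbb M/y^n)^\wedge[1/t],$$
where $\wedge$ denotes derived $p$-adic completion.

On an affinoid perfectoid $U$ where $\mathbb M$ is free, $R\Gamma(U,\mathbb M/y^n)$ is almost isomorphic to the derived complete module $(\mathbb A_{\inf,X}(U)/y^n)^r$. So the completion map is an almost isomorphism, and the right-hand side is
$$R\Gamma(X,\mathbb V_y(\mathbb M)\otimes\mathbb B_y/y^n).$$
It remains to see that the natural map from $R\Gamma(X,\mathbb V_y(\mathbb M)/y^n)$ to this complex is an isomorphism. By dévissage we may take $n=1$. The assertion then follows from Proposition 1.3 (1), applied to a $\pi_1(X)$-stable lattice. ∎

## 8. Convergent isocrystals

Let $y\neq(p)$ be admissible with $t,\mu\in pV_y$, and write $V=V_y$. The projection $Y^{(1)}\to Y$ is an isomorphism of schemes. We use it to identify isocrystals on $Y$ with isocrystals on $Y^{(1)}$. This accounts for the Frobenius in the $W(k)$-algebra structure in Theorem 0.2.

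Since $u$ maps into $pV$, the rings $D^n\widehat\otimes V$ and $\mathcal O_y^+(U)$ are $p$-adic PD-thickenings of schemes over $Y^{(1)}$, with PD-ideal $(p)$. A crystal on $Y^{(1)}/W(k)$ can be evaluated on them.

Let $\mathcal E$ be a convergent isocrystal, and let $E$ be a lattice in it, that is, a coherent $p$-torsion free crystal with $E[1/p]=\mathcal E$. Put
$$\mathcal E_y(U)=E(\mathcal O_y^+(U))[1/p].$$
Then $\mathcal E\mapsto\mathcal E_y$ is an exact tensor functor to vector bundles over $\mathcal O_y$.

**Theorem 8.1.** *The bundle $\mathcal E_y$ is free on $\widetilde X$, and the functor $\mathbb V_y(\mathcal E)=H^0(\widetilde X,\mathcal E_y)$ has the properties stated in Theorem 0.2.*

*Proof.* Replacing $E$ by its double dual, we may assume that its value $E_0$ on $Y^{(1)}$ is torsion free. The modules $E(D^\bullet\widehat\otimes V)$ define a model at $y$ with generic fiber $\mathcal E_y$. By Proposition 2.2, its special fiber is the pullback of $E_0$ by the relative Frobenius.

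The crystalline Chern classes of the value of any lattice in a convergent isocrystal vanish [ES1, Proposition 3.1]. So the special fiber is neutral, and Theorem 6.1 gives the first assertion. By the equivalence following Proposition 1.3, $\mathbb V_y$ is an exact tensor functor.

For the formula for morphisms, we use internal Homs. It suffices to prove that
$$H^0_{\rm crys}(Y^{(1)},E)\otimes_{W(k)}C_y\to H^0(X,\mathcal E_y)\tag{8.2}$$
is bijective.

We first work on an affine open with invertible coordinates. Let $N_0$ be the value of $E$ on the framed lifting over $W(k)$, and put $N=N_0\widehat\otimes_{W(k)}V$. Then
$$\mathcal E_y(U_\infty)=\Bigl(\widehat{\bigoplus_\alpha}\;N\,[T^\flat]^\alpha\Bigr)[1/p],\qquad\alpha\in(\mathbb Z[1/p]\cap[0,p))^d.$$
The generator $\gamma_i$ of $\Gamma$ multiplies $[T^\flat]^\alpha$ by $q^{\alpha_i}$.

Put $\lambda=q^p-1=\mu\tilde\xi$, which lies in $p^2V$, and put $\partial_i=\nabla_{T_i\partial/\partial T_i}$. On $N$, the element $\gamma_i$ acts by the Taylor series:
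$$\gamma_i-1=\lambda\,\partial_i\sum_{n\geq1}\frac{\lambda^{n-1}}{n!}(\partial_i-1)\cdots(\partial_i-n+1).$$
The sum is congruent to $1$ modulo $p$, so it is invertible. Hence $N^\Gamma=N^{\nabla=0}$.

If $\alpha_i\neq0$, then $q^{\alpha_i}-1$ is a nonzero divisor of $\mu$ in $V$. So $\lambda\in(q^{\alpha_i}-1)\mathfrak m$, and $\gamma_i-1$ acts on $N[T^\flat]^\alpha$ as $q^{\alpha_i}-1$ times an automorphism. This summand therefore has no invariants. We conclude that the sections of $\mathcal E_y$ over the generic fiber of our affine open are $N^{\nabla=0}[1/p]$.

The ring $V$ is the $p$-adic completion of a free $W(k)$-module. Hence $-\widehat\otimes_{W(k)}V$ preserves kernels of maps between $p$-adically complete torsion free modules. In particular $N^{\nabla=0}=N_0^{\nabla=0}\widehat\otimes V$.

Apply this to a finite affine covering and its intersections, and take equalizers. Since $H^0_{\rm crys}(Y^{(1)},E)$ is a finite $W(k)$-module, we obtain the bijectivity of (8.2). ∎
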